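\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sd}{\mathsf d}
\newcommand{\sk}{\mathsf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[The phase-field Willmore flow through a collision]{The phase-field Willmore flow\\ with volume constraint\\ through a collision of interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sharp interface limit of the planar phase-field Willmore flow with volume constraint is determined beyond a non-degenerate collision of interfaces. It is not the classical flow, in which the colliding arcs pass through each other. The arcs reconnect at the collision time $T$, and a single transversal crossing opens with an angle of order $(t-T)^{1/4}$. The proof combines the gradient flow structure with an inequality for a fourth order Toda equation.
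\end{abstract}

\maketitle

\section{Introduction}\label{sec:int}

Consider, in a smooth bounded domain $\Omega\subset\RR^2$ and for a small parameter $\e>0$, the problem
\begin{align}
&\e^4\partial_t v-\e^2\Delta\mu+W''(v)\,\mu-\overline{W''(v)\,\mu}=0 &&\text{in }(0,\infty)\times\Omega\,,\label{a1}\\
&\mu=-\e^2\Delta v+W'(v) &&\text{in }(0,\infty)\times\Omega\,,\label{a2}\\
&v(0)=q(d_0/\e) &&\text{in }\Omega\,,\label{a3}
\end{align}
with homogeneous Neumann conditions for $v$ and $\mu$. Here $W(r)=(1-r^2)^2/2$, $q=\tanh$, and the bar denotes the mean over $\Omega$. The smooth function $d_0$ vanishes exactly on a finite union $\Gamma^*(0)\subset\Omega$ of disjoint smooth Jordan curves, is a signed distance near them, and is locally constant near $\partial\Omega$.

This is the vesicle model of Du, Liu, and Wang \cite{DLW04}, with the volume constraint alone. Colli and Lauren\c cot \cite[Theorem~1]{CL11} proved that it has a unique global solution $v_\e$, whose mean is conserved. For our data $v_\e$ is smooth by parabolic regularity. With $c_0:=\int q'^2=4/3$, it satisfies
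\begin{equation}\label{a4}
\frac{dE}{dt}=-D\,,\qquad E:=\frac1{2c_0\e^3}\int_\Omega\mu^2\,dx\,,\qquad D:=\frac\e{c_0}\int_\Omega(\partial_tv)^2\,dx\,.
\end{equation}
The energy $E$ approximates $\cW(\Gamma):=\frac12\int_\Gamma\kappa^2\,ds$, see \cite{RS06}, and the formal limit of \eqref{a1}-\eqref{a3} is the Willmore (or elastic) flow with volume constraint,
\begin{equation}\label{a5}
V=-\kappa_{ss}-\frac12\kappa^3+\lambda(t)\,,\qquad\int_\Gamma V\,ds=0\,.
\end{equation}
The unit normal $\nu$ points into the positive phase, $V\nu$ is the normal velocity, and $\kappa\nu$ is the curvature vector. We refer to \cite{LM00,Wa08} for the formal asymptotics and to \cite{HSW26} for \eqref{a5}. Without the constraint, and for data close to a high order expansion, Fei and Liu \cite{FL21} proved convergence in dimensions two and three as long as the limit flow is smooth and embedded.

Embeddedness, however, can be lost in finite time \cite{Bl10,MS03}, and the passage through such events is a principal reason for using phase fields. The simulations of Esedo\=glu, R\"atz, and R\"oger \cite{ERR14} and of Bretin, Masnou, and Oudet \cite{BMO15} show that colliding diffuse interfaces in the plane form crosses, which these authors relate to the saddle solution \cite{DFP92} of the Allen-Cahn equation; see also \cite{RR21}. The question of which sharp evolution is then approximated is raised in \cite{ERR14}, and we know of no rigorous result past the first contact. We answer it here for non-degenerate collisions.

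Let $\Gamma^*(t)\subset\Omega$ be the smooth immersed solution of \eqref{a5} starting from $\Gamma^*(0)$, defined up to a time larger than $T>0$. We assume that it is embedded for $t<T$ and that $\Gamma^*(T)$ has exactly one multiple point, which is a double point. In suitable coordinates, $\Gamma^*(t)$ consists near this point of two graphs $y=\rho_1^*(x,t)$ and $y=-\rho_2^*(x,t)$, tangent to the $x$-axis at the origin when $t=T$, and the gap $g^*:=\rho_1^*+\rho_2^*$ is positive for $t<T$. The collision is \emph{non-degenerate} if
\begin{equation}\label{a6}
k:=\partial_x^2g^*(0,T)>0\qquad\text{and}\qquad\partial_tg^*(0,T)<0\,.
\end{equation}
This occurs for a non-empty open set of initial curves: take two touching ovals for which $\kappa_{ss}$ is large at the contact, and move them slightly apart. After changing $v$ into $-v$ if necessary, the gap lies in the negative phase.

To describe the limit, fix a small $r_0>0$ and call $\{|x|,|y|\le r_0\}$ the \emph{box}. Multiply the heights $\rho_i^*(\cdot,T)$ by a cut-off function of $x/r_0$ which vanishes for $|x|\le r_0$ and equals one for $|x|\ge2r_0$. This turns $\Gamma^*(T)$ into a smooth immersion $\gamma:S\to\Omega$ which covers a segment of the $x$-axis twice. Cutting the two copies at $x=0$ and gluing them crosswise gives another smooth immersion $\hat\gamma:\hat S\to\Omega$. The set $\Gamma^*(T)$ is a normal graph of class $C^{1,1}$ over $\hat\gamma$; for instance, two touching ovals become a figure eight.

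A \emph{reconnected flow} on $[T,T+\delta]$ is a family $\hat\Gamma(t)$ of normal graphs over $\hat\gamma$, starting from $\Gamma^*(T)$, with the following properties.
\begin{itemize}
\item[(i)] The graph function is bounded by $r_0$, belongs to $L^\infty(T,T+\delta;H^2)\cap H^1(T,T+\delta;L^2)$, and is in $H^4(\hat S)$ for almost every $t$.
\item[(ii)] For $t>T$ there is exactly one multiple point. Its abscissa $x_c(t)$ and the heights $y_1,y_2$ of the two branches in the box satisfy $|y_1-y_2|\ge c\,(t-T)^{1/4}|x-x_c(t)|$ for some $c>0$.
\item[(iii)] The phases $\Omega^\pm(t)$, which alternate across $\hat\Gamma(t)$, have constant area, and \eqref{a5} holds almost everywhere with $\nu$ pointing into $\Omega^+(t)$.
\end{itemize}
Note that $\nu$, and with it the pressure $\lambda\nu$, changes sign along each branch at the crossing.

\begin{theorem}\label{th:a1}
Assume \eqref{a6}. There is $\delta>0$ such that a reconnected flow on $[T,T+\delta]$ exists and is unique. Set $\Gamma^0(t):=\Gamma^*(t)$ for $t\le T$ and $\Gamma^0(t):=\hat\Gamma(t)$ for $t>T$, and let $\Omega^\pm(t)$ be the corresponding phases. Then, as $\e\to0$ and uniformly in $t\in[0,T+\delta]$,
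\begin{gather*}
\{v_\e(t)=0\}\to\Gamma^0(t)\ \text{ in the Hausdorff distance},\\
v_\e(t)\to\mathbf 1_{\Omega^+(t)}-\mathbf 1_{\Omega^-(t)}\ \text{ in }L^1(\Omega)\,,\qquad E(t)\to\cW(\Gamma^0(t))\,.
\end{gather*}
In addition, there are $c,C>0$ such that
\begin{equation}\label{a7}
c\,(t-T)^{1/4}\le\cW(\Gamma^0(T))-\cW(\Gamma^0(t))\le C\,(t-T)^{1/4}\,,\quad t\in[T,T+\delta]\,,
\end{equation}
and, as $t\searrow T$, the angle of the crossing is
\begin{equation}\label{a8}
\big(c_*k+o(1)\big)(t-T)^{1/4}\,,\qquad c_*:=\frac8\pi\int_0^\infty\xi^2e^{-\xi^4}d\xi\,.
\end{equation}
\end{theorem}

The classical solution $\Gamma^*$ stays smooth after $T$, acquires two crossings, and loses energy at a finite rate. Theorem~\ref{th:a1} shows that the phase fields leave it at once. Nothing is assumed about $v_\e$ at positive times. The theorem does not address degenerate or subsequent collisions, nor surfaces in $\RR^3$, for which the simulations in \cite{ERR14} suggest a different behaviour.

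In Section~\ref{sec:tl} we reduce \eqref{a1}-\eqref{a2} to equations on the zero set of $v$. The use of Fermi coordinates and the appearance of the Toda system follow the elliptic theory of del Pino, Kowalczyk, Pacard, and Wei \cite{DKPW10,DKW11} and of Wang and Wei \cite{WW19}. The collision is decided on lengths of order $\sqrt\e$ and times of order $\e^2$, where the gap is driven by a functional built on the Toda equation. Section~\ref{sec:to} shows that this functional has no critical point of negative energy, so that the layers cannot remain stuck to each other.

In Subsection~\ref{sec:bc} we follow the solution up to the contact by a relative energy argument, in the spirit of \cite{FLS20,SS04}. In Subsection~\ref{sec:co} we show that the contact releases energy, that this loss is compatible only with a single crossing, and that a single crossing forces further dissipation. The transmission conditions are derived in Subsection~\ref{sec:cr}. They use a description of the bounded Jacobi fields of four-ended solutions with small angle, which is close to results in \cite{KLP12} and which we prove directly. Convergence is established in Subsection~\ref{sec:cv} and uniqueness in Section~\ref{sec:un}.

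\section{Transition layers}\label{sec:tl}

\subsection{Setting}\label{sec:se}

Curves are written as normal graphs $\gamma(\theta)+\rho(\theta)n(\theta)$, the normal $n$ pointing towards the positive phase. Near time $T$ the reference $\gamma$ is that of the Introduction, and $\rho^\circ$ is the graph function of $\Gamma^*(T)$. In the box the two arcs are $y=\rho_1(x)$ and $y=-\rho_2(x)$, and we put
$$
g:=\rho_1+\rho_2\,,\qquad\vartheta:=|\rho_1'|+|\rho_2'|\,.
$$
Restrictions to these arcs, viewed as functions of $x$, carry the subscripts $1$ and $2$. Near a time $t'<T$ the reference is $\Gamma^*(t')$, $\rho^\circ=0$, and there is no box.

Let $\Gamma:=\{v=0\}$, and let $\sd$ be the distance to $\Gamma$ with the sign of $v$. If $d_i$ is the distance to the $i$-th arc, set $Q:=e^{-2(d_1+d_2)/\e}$ in the box and $Q:=0$ elsewhere. On $\Gamma$ we write $d:=d_1+d_2$ for the distance to the other arc. Throughout this section we assume that, up to the time considered, $\Gamma$ is a graph with $g>0$ and
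\begin{equation}\label{H}
\|\rho-\rho^\circ\|_{C^1}+\|Q\|_\infty+\|v-q(\sd/\e)\|_\infty\le\eta\,.
\end{equation}
The small constants $\beta$ (introduced below), $r_0$, and $\eta$ are chosen in this order, and $\e$ is then small. The symbol $\lesssim$ hides constants independent of $\e$ and of time.

\emph{Until the end of the proof of Lemma~\ref{le:b3}, lengths are measured in units of $\e$ and time in units of $\e^4$.} Thus
$$
\partial_tv+L\mu=\Lambda(t)\,,\qquad\mu=-\Delta v+W'(v)\,,\qquad L:=-\Delta+W''(v)\,,
$$
with $\|\mu\|_2^2=2c_0\e E$, $\|\partial_tv\|_2^2=c_0\e^5D$, and $|\Lambda|\lesssim\e^{3/2}$. Since $|v|\le2$ and $\partial_tv$ has mean zero,
$$
\frac12\frac d{dt}\|\partial_tv\|_2^2+\|L\partial_tv\|_2^2=-\int W'''(v)\mu\,(\partial_tv)^2\le\|L\partial_tv\|_2^2+C\|\partial_tv\|_2^2\,.
$$
Now $\|\partial_tv(0)\|_2^2\lesssim\e^3$ and $\int\|\partial_tv\|_2^2\,dt\lesssim\e$. Hence $\|\partial_tv\|_2^2+\|\mu\|_{H^2}^2\lesssim\e$.

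Interior parabolic estimates bound all space derivatives of $v$. By \eqref{H} and interpolation, $v$ is close in $C^4$ to a planar profile near each point of $\Gamma$. Therefore the curvature $\kappa$ of $\Gamma$ is small, and all its derivatives are bounded.

We write $[\xi](X)$ for a norm of $\xi$ on the unit ball, or the unit arc, centred at $X$. The envelope of a function $F\ge0$, defined on the domain or on $\Gamma$, is $F^\sharp(X):=\sup_Ye^{-\beta|X-Y|}F(Y)$. Put
$$
\sa:=\e+[\mu]_{H^2}^\sharp\,,\qquad\sbb:=|\Lambda|+[\partial_tv]_{L^2}^\sharp\,,\qquad\omega:=\sa+|\kappa|^\sharp+Q^\sharp\,.
$$
Then $\sbb\lesssim\sa\lesssim\sqrt\e$, and $\omega$ is small. Moving a point to its nearest point on either arc does not decrease $Q$, and $|d'|\lesssim\sup\vartheta\ll\beta$. Consequently $Q^\sharp\lesssim Q+\e^{10}$ on $\Gamma$.

We denote by $\omega^{\alpha-}$ a power $\omega^{\alpha-\iota}$, where $\iota>0$ can be made arbitrarily small by decreasing $\beta$. Such factors absorb powers of $\log(1/\omega)$ and the variation of envelopes over distances $O(\log(1/\omega))$. Interpolation gives $|\kappa^{(j)}|\lesssim\omega^{1-}$ for $j\le3$. We fix $\beta$ so that $\iota\le1/100$ in all the estimates below.

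Let $\ell$ be a function on $\Gamma$ with bounded derivatives and $|\ell-5\log(1/\omega)|\le1$. The Fermi coordinates $(s,z)$ of each arc are regular for $|z|\le10\ell$. Fix a smooth non-decreasing $\chi_0$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$, and $\zeta\in C_c^\infty(-1,1)$ with $\int\zeta q'=1$. A point lies in the tubes of at most two arcs. If $(s_i,z_i)$ are its coordinates, write $q_i:=q(z_i)$ and $\chi_i:=\chi_0(\ell(s_i)-|z_i|)$. For a function $\sk$ on $\Gamma$, let $\cT\sk:=\sum_i\chi_i\,\sk(s_i)\,q'(z_i)$. We define $h$, $\phi$, and $\psi$ by
\begin{equation}\label{b1}
h:=\int\mu\,\zeta\,dz\,,\qquad v=\sgn v+\sum_i\chi_i\,(q_i-\sgn z_i)+\phi\,,\qquad\mu=\cT h+\psi\,,
\end{equation}
and set $H:=h_1+h_2$ in the box.

\subsection{Structure of the layers}\label{sec:st}

In the next lemma, the triple $([\cdot]_0,[\cdot]_2,\operatorname{tr}\xi)$ is either $([\cdot]_{C^{1/2}},[\cdot]_{C^{2,1/2}},\xi|_\Gamma)$ or $([\cdot]_{L^2},[\cdot]_{H^2},\int\xi\zeta\,dz)$.

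\begin{lemma}\label{le:b1}
There is a universal $\beta_0>0$ with the following property. If $\log\varpi$ is $\beta_0$-Lipschitz, $\xi$ satisfies the Neumann condition, and $[L\xi+\cT\sk]_0+[\operatorname{tr}\xi]_2\le\varpi$, then $[\xi]_2+[\sk]_0\lesssim\varpi$. This remains true if the potential of $L$ is perturbed by a function which is small in $C^{1/2}$. Moreover,
\begin{equation}\label{b2}
[\xi]_{H^2}(X)\lesssim\sup_Ye^{-3|X-Y|/2}\big([L\xi]_{L^2}+\mathbf 1_{\{|\sd|\le3\}}[\xi]_{L^2}\big)(Y)\,.
\end{equation}
\end{lemma}

\begin{proof}
The bounded solutions in $\RR^2$ of $L_0\xi:=-\Delta\xi+W''(q(z))\xi=0$ are the multiples of $q'$, see \cite{DKW11}. By translation and compactness, it follows that $\sup[\xi]_2\lesssim\sup[L_0\xi]_0$ when $\int\xi q'dz=0$ for all $s$. In general, write $\xi=\xi^\perp+\alpha(s)q'$ with $\xi^\perp$ of this kind, and let $f=L_0\xi+\sk q'$. Then $L_0\xi^\perp=f^\perp$, $\alpha=\operatorname{tr}\xi-\operatorname{tr}\xi^\perp$, and $\sk=\alpha''+c_0^{-1}\int fq'dz$. This proves the first assertion for a straight layer and $\varpi=1$.

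Fix a large $R$. Near a point with $|\sd|\le R$, apply this estimate after multiplying $\xi$ and $\sk$ by cut-off functions of $s/R$ and $z/R$. Near other points, apply in the same way the estimate for $-\Delta+4$ with Neumann conditions. With $\beta_0=1/R$, the commutators, the tails of $\cT\sk$, and the errors in the coefficients are at most $(C/R+o(1))\,\varpi\sup\big(([\xi]_2+[\sk]_0)/\varpi\big)$, where $o(1)\to0$ with $\eta$ and $\e$. They can therefore be absorbed.

Finally, $W''(v)\ge3$ where $|\sd|\ge2$. Thus \eqref{b2} is the exponentially weighted energy estimate for $-\Delta+\max\{W''(v),3\}$.
\end{proof}

We take $\beta\le\beta_0/10$. The same proof applies in the whole plane to functions growing more slowly than $e^{\beta_0|X|}$.

\begin{lemma}\label{le:b2}
We have
\begin{gather}
\omega\lesssim\sa+Q^\sharp\,,\qquad\sa\lesssim\e+|h|^\sharp+\sbb\,,\label{b3}\\
[h'']_{L^2}\lesssim\sbb+\sa\,\omega^{1-}\,,\qquad[\psi]_{H^2}\lesssim\sbb+\sa\,\omega^{0-}\big(Q^\sharp+\omega e^{-|\sd|}\big)\,,\label{b4}\\
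[\phi]_{C^{2,1/2}}+[\kappa-h]_{C^{1/2}}\lesssim Q^\sharp+\sbb+\sa^{2-}\,.\label{b5}
\end{gather}
Given $\eta'>0$, at all points of $\Gamma$ where $\vartheta+\omega$ is small enough we have
\begin{equation}\label{b6}
|\kappa-h-24Q|\le\eta'Q+C(\eta')\,(\sbb+\sa\,\omega^{0.95})\,.
\end{equation}
\end{lemma}

\begin{proof}
The interaction of the two layers is
$$
\mathcal I:=W'(q_1+q_2+1)-W'(q_1)-W'(q_2)=6(1+q_1)(1+q_2)(q_1+q_2)\,,
$$
which is $O(Q)$ together with its derivatives. Let $\tilde L$ have the potential $\int_0^1W''(v-l\phi)\,dl$. Inserting \eqref{b1} in the definition of $\mu$ gives
\begin{equation}\label{b7}
\tilde L\phi+\cT\kappa=\mu-\chi_1\chi_2\mathcal I+O(\omega^{2-})\,,\qquad\phi=-\chi_2(1+q_2)\ \text{ on the first arc},
\end{equation}
and symmetrically on the second arc. Lemma~\ref{le:b1} yields $|\phi|+|\kappa|\lesssim\sa+Q^\sharp+\omega^{2-}$. Taking envelopes and absorbing the last term, we obtain the first part of \eqref{b3} and $|\phi|\lesssim\omega$.

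Next, $|W''(v)-W''(q_i)|\,q'(z_i)\lesssim Q+\omega e^{-|z_i|}$ and $[h]_{H^2}\lesssim\sa$. Hence
$$
[L\psi-\cT h'']_{L^2}\lesssim\sbb+\sa\,\omega^{0-}(Q^\sharp+\omega e^{-|\sd|})\,,\qquad\Big[\int\psi\zeta\,dz\Big]_{H^2}\lesssim\sa\,\omega^{1-}\,.
$$
Lemma~\ref{le:b1} bounds $[\psi]_{H^2}+[h'']_{L^2}$ by $C(\sbb+\sa\omega^{1-})$, and \eqref{b2} then gives \eqref{b4}. It follows that $[\mu]_{H^2}\lesssim|h|^\sharp+\sbb+\sa\omega^{1-}$, which completes \eqref{b3}. Subtracting $\cT h$ from both sides of \eqref{b7} and using Lemma~\ref{le:b1} again, we get \eqref{b5}.

If \eqref{b6} fails, then by \eqref{b5} it fails along a sequence of points at which $\vartheta+\omega\to0$ and $\sbb+\sa\omega^{0.95}=o(Q)$. Divide $\phi$ and $\kappa-h$ by the value of $Q$ at these points. A subsequence converges to a solution of
$$
L_0\xi+\sk q'=12\,q'e^{-2z}\,,\qquad\xi(s,0)=-2\,,
$$
growing at most like $e^{2\beta|X|}$. It is unique by Lemma~\ref{le:b1}, hence independent of $s$. Testing with $q'$ gives $c_0\sk=12\int q'^2e^{-2z}dz=32$. So $\sk=24$, a contradiction.
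\end{proof}

\subsection{The reduced equation}\label{sec:re}

We cut the tube of each arc at the middle of the gap by means of $\chi:=\chi_0(\ell-|z|)\,\chi_0(z+d/2)$, the second factor being omitted outside the box. With $J:=1-\kappa z$, define
$$
V:=-\frac1{c_0}\int\partial_tv\;\chi v_z\,J\,dz\,,\qquad\lambda:=-\frac{2\Lambda}{c_0}\,.
$$

\begin{lemma}\label{le:b3}
In the sense of distributions on $\Gamma$,
$$
V=\lambda-h''-\tfrac12h^3-48\,QH+f_0+f_1'+f_2''\,,\qquad|f_j|\lesssim\omega^{0-}R_j\,,
$$
where
\begin{align*}
R_0&:=\sa Q\,(\vartheta+\omega^{1/10})+\sa\omega^3+\sbb(\omega+\sqrt Q)\,,\\
R_1&:=\sa(Q+\omega^2)+\sbb(\omega+\sqrt Q)\,,\qquad R_2:=\sbb+\sa\omega\,.
\end{align*}
\end{lemma}

\begin{proof}
We have $\Delta=\partial_z^2-\kappa J^{-1}\partial_z+\Delta_z$ with $\Delta_z=J^{-2}\partial_s^2+\kappa'zJ^{-3}\partial_s$. Differentiating the definition of $\mu$ gives $Lv_z=\mu_z-\kappa^2J^{-2}v_z+(\partial_z\Delta_z)v$. For a test function $\varphi(s)$ and $\tilde\varphi:=\varphi\chi$, the symmetry of $L$ then yields
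\begin{multline}\label{b8}
\iint(\Lambda-\partial_tv)\,\tilde\varphi v_zJ=\iint\Big(\frac\kappa2\tilde\varphi-\frac J2\tilde\varphi_z\Big)\mu^2\\
+\iint\mu\Big[\tilde\varphi\,(\partial_z\Delta_z)v-\tilde\varphi\,\frac{\kappa^2}{J^2}v_z-2\nabla\tilde\varphi\cdot\nabla v_z-v_z\Delta\tilde\varphi\Big]J\,.
\end{multline}
In the rest of the proof we omit factors $\omega^{0-}$ and work on the first arc. The left-hand side of \eqref{b8} is $c_0\int\varphi\,(V-\lambda+O(R_0))\,ds$.

On the support of $\chi$, the tail $\mathsf t:=e^{-2d_2}$ of the second layer satisfies $\mathsf t^2+\mathsf tq'\lesssim Q$. Write $v=q(z)+\tilde v$ and $\mu=hq'(z)+\tilde\mu$. By Lemma~\ref{le:b2}, $[\tilde v]_{C^2}\lesssim\mathsf t+Q+\sbb+\sa^2$ and $|\tilde\mu|\lesssim\sa\mathsf t+R_2$. Therefore, on this support,
\begin{equation}\label{b9}
\int|\mu|\,[\tilde v]_{C^2}\,dz\lesssim R_1\,,\qquad\int|\tilde\mu|\,q'\,dz\lesssim R_2\,,\qquad\int\tilde\mu^2dz\lesssim\sa R_2\,.
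\end{equation}
Note that $\omega R_2\lesssim R_1\lesssim R_2$ and $\omega R_1\lesssim R_0$. Since $q'$ is even, \eqref{b9} gives
$$
\int\chi\mu v_z=c_0h+O(R_2)\,,\quad\int\chi z\mu v_z=O(R_2)\,,\quad\int\chi\mu^2=c_0h^2+O(\sa R_2)\,,
$$
also if powers of $J$ are inserted. Tangential derivatives of $v$ fall on $\tilde v$ only, and $\sa|\kappa-h|\lesssim R_1$. Hence the terms of \eqref{b8} in which $\chi$ is not differentiated add up to
$$
\int\Big\{\Big(-\frac{c_0}2h^3+O(\omega R_1)\Big)\varphi+O(R_1)\,\varphi'-\big(c_0h+O(R_2)\big)\varphi''\Big\}\,ds\,.
$$

Where $|z|=\ell+O(1)$ we have $|\mu|\lesssim\sbb+\sa(Q+\omega^5)$ and $|\nabla v|+|\nabla^2v|\lesssim\omega$. This region contributes only admissible errors.

It remains to consider $z=-d/2+O(1)$, where $e^{-|\sd|}\lesssim Q^{1/4}$. Put $\mathsf t_1:=2e^{2z}$ and $\mathsf t_2:=2Qe^{-2z}$. Since $z_2=-d-z+O(\vartheta+\omega)$ in $C^2$, Lemma~\ref{le:b2} gives
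\begin{align*}
v&=-1+\mathsf t_1+\mathsf t_2+O\big((\vartheta+\omega)\sqrt Q+Q+\sbb+\sa^2\big)\quad\text{in }C^2\,,\\
\mu&=2h_1\mathsf t_1+2h_2\mathsf t_2+O\big(\sa(\vartheta+\omega)\sqrt Q+\sa Q+\sbb+\sa\omega Q^{1/4}\big)\,.
\end{align*}
By Young's inequality, $\omega Q^{3/4}\le Q\omega^{1/10}+\omega^3$ and $\omega^2\sqrt Q\le Q\omega+\omega^3$. So the remainders contribute $O(R_0)$ to the coefficient of $\varphi$. The same holds for the term $\chi_z\mu^2$ and for the terms containing $\kappa$, $\chi_s$, or $\chi_{ss}$, these three factors being $O(\vartheta+\omega)$. The coefficient of $\varphi'$ is $O(R_1)$. What is left is $\varphi$ times $-\int\mu\,(2\chi_zv_{zz}+\chi_{zz}v_z)\,dz$, evaluated on the leading terms. It equals
$$
\int\chi_z\,(\mu_zv_z-\mu v_{zz})\,dz=-16(h_1+h_2)\,\mathsf t_1\mathsf t_2=-48\,c_0\,QH\,.\qedhere
$$
\end{proof}

\emph{We now return to the original variables.} Thus $\kappa$ and $h$ are divided by $\e$, $V$ and $\lambda$ are divided by $\e^3$, and the envelopes have rate $\beta/\e$. Only $z$ remains stretched. Set
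$$
a:=\frac\sa\e\,,\qquad b:=\frac\sbb{\e^3}\,,\qquad m:=\frac{24Q}\e\,,\qquad\mathsf e:=\e^2b+\omega^{0.95}a\,,
$$
together with $A:=\sup a$ and $\omega_\infty:=\sup\omega$. Unless otherwise stated, norms are taken on $\Gamma$. From the definitions and Lemma~\ref{le:b2},
\begin{gather}
\|a\|_2\lesssim1\,,\qquad1\le A\lesssim\e^{-1/2}\,,\qquad|h|+\mathsf e\lesssim a\,,\qquad\omega\simeq\e(a+m)\ \text{ on }\Gamma\,,\notag\\
|v-\sgn v|\lesssim e^{-\beta|\sd|/\e}+\sa\ \text{ in }\Omega\,,\label{b10}\\
|\kappa-h-m|\le\eta'm+C(\eta')\,\mathsf e\,.\label{b11}
\end{gather}
We choose $r_0$ and $\eta$ so that \eqref{b11} always holds with $\eta'=1/2$. Lemma~\ref{le:b3} becomes
\begin{equation}\label{b12}
V=\lambda-h''-\frac12h^3-\frac{2m}\e H+f_0+f_1'+f_2''\,,
\end{equation}
with
\begin{equation}\label{b13}
\begin{split}
|f_0|&\lesssim\omega^{0-}\Big(\frac{ma}\e(\vartheta+\omega^{1/10})+\omega a^3+b(\omega+\sqrt Q)\Big)\,,\\
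|f_1|&\lesssim\omega^{0-}(ma+\e a^3)+\e b\,,\qquad|f_2|\lesssim\mathsf e\,.
\end{split}
\end{equation}
We call a time \emph{regular} if $D\le\e^{-5/2}$. The initial time is regular, and by \eqref{a4} the other times form a set of measure $O(\e^{5/2})$.

\begin{corollary}\label{co:b4}
At all times,
\begin{equation}\label{b14}
\begin{gathered}
E\ge\tfrac12\|h\|_2^2-C\|\mathsf e\|_2\,,\qquad\|V\|_2^2\le(1+C\omega_\infty^{0.9})\,D\,,\\
|\lambda|+\|b\|_2+\sqrt\e\,\sup b\lesssim\sqrt D+A\,.
\end{gathered}
\end{equation}
At regular times,
\begin{equation}\label{b15}
a\lesssim1+|h|^\sharp\,,\qquad\omega_\infty\lesssim\|m\|_1^2+\e^{0.66}\,,\qquad\|\mathsf e\|_2\lesssim\|m\|_1^{1.9}+\e^{0.6}\,.
\end{equation}
\end{corollary}

\begin{proof}
The normal segments $|z|<\frac14\log(1/\omega)$ are disjoint, since $\omega\ge Q$. Integrating $\mu^2$ over them and using \eqref{b9} gives the first bound. The second follows from the Cauchy-Schwarz inequality, because $\int\chi^2v_z^2J\,dz=c_0+O(\omega^{1-})$ and the overlap of the two tubes contributes $O(\omega^{1-})$. By definition, $\|b\|_2+\sqrt\e\sup b\lesssim\sqrt D+|\lambda|$. Testing \eqref{b12} with a bump function supported outside the box gives $|\lambda|\lesssim\sqrt D+A+o(1)\|b\|_2$, whence \eqref{b14}.

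At a regular time $\e^2b\lesssim1$, so \eqref{b3} gives the bound on $a$. By \eqref{b4} and interpolation,
$$
\e A\lesssim\e\,(1+\|h''\|_2^{1/4})\lesssim\e^{11/16}+\e^{1/2}\omega_\infty^{0.99/4}\,,
$$
and so $\omega_\infty\lesssim\max Q+\e^{0.66}$. At a closest pair of points of the two arcs the tangents are parallel. Hence $Q\ge\frac12\max Q$ on an arc of length $c\,\e\,\omega_\infty^{-1/2}$, and $\max Q\lesssim\|m\|_1\sqrt{\omega_\infty}$. The last two bounds follow.
\end{proof}

We next control the motion of $\Gamma$. Put $u:=V/(n\cdot\nu)$, and let $\rho^*(t)$ be the graph function of $\Gamma^*(t)$.

\begin{lemma}\label{le:b5}
We have $\|m\|_1\lesssim1$ and, for $t'\le t$,
\begin{equation}\label{b16}
\|\rho(t)-\rho^*(t')\|_{C^1}\lesssim\|\rho(t)-\rho^*(t')\|_2^{1/4}\,,\qquad\|\rho(t)-\rho(t')\|_2\lesssim\int_{t'}^t\sqrt D+\e^{3/2}\,.
\end{equation}
There is $\delta_1>0$, independent of $\e$, such that \eqref{H} persists for a time $\delta_1$ after any time at which $\|\rho-\rho^\circ\|_2\le\delta_1$. Finally, there is a function $\bar\rho$ such that $|\bar\rho-\rho|\lesssim\e$, $\|\partial_t\bar\rho\|_2\lesssim\sqrt D$, and
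\begin{equation}\label{b17}
\Big|\int\varphi\,(\partial_t\bar\rho-u)\,d\theta\Big|\le C(K)\,\e^{-0.02}\big(\e+\sqrt{\e\|m\|_1}\big)\|\varphi\|_{C^1}\quad\text{if }D+A\le K\,.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{b11}, $r:=\rho(t)-\rho^*(t')$ satisfies $r''\ge cm-Ca$. Integration gives $\|m\|_1\lesssim1$ and $r'(\theta+l)\ge r'(\theta)-C\sqrt l$ for $l>0$. Thus $|r'|\ge\frac12\|r'\|_\infty$ on an interval of length $c\|r'\|_\infty^2$, which proves the first part of \eqref{b16}. Integration over intervals of length $\e$ gives $Q\lesssim\|r'\|_\infty+\sqrt\e$.

By Lemma~\ref{le:b2}, for $|l|\le1/2$ the set $\{v=l\}$ is the graph of $\rho+\e q^{-1}(l)/(n\cdot\nu)+O(\e\omega)$. The average $\tilde\rho$ of these functions over $l$ satisfies $\|\tilde\rho-\rho\|_2\lesssim\e\|\omega\|_2\lesssim\e^{3/2}$. Moreover, $-\partial_t\tilde\rho$ is the integral of $\partial_tv$ over a segment of length $O(\e)$, so $\|\partial_t\tilde\rho\|_2\lesssim\sqrt D$. This proves \eqref{b16}.

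Since $|v-q(\sd/\e)|\lesssim\sqrt{\max Q}+\sqrt\e$, the left-hand side of \eqref{H} is at most $\eta/2$ as long as $\|\rho-\rho^\circ\|_2$ is small. Persistence now follows from \eqref{a4}, \eqref{b16}, and continuity in time.

Let $\Psi(r):=c_0^{-1}\int_{-1}^r(1-l^2)_+\,dl$ and $l_\e:=\e|\log\e|$. On the line $\gamma(\theta)+yn(\theta)$ consider the interval
$$
I:=\big[\tilde\rho-\min\{l_\e,(\tilde\rho_1+\tilde\rho_2)/2\},\ \tilde\rho+l_\e\big]\,,
$$
the minimum being $l_\e$ outside the box, and set $\bar\rho:=\max I-\int_I\Psi(v)\,dy$. By \eqref{b10}, $\int_I(v-\sgn v)^2dy\lesssim\e$. This gives $|\bar\rho-\rho|\lesssim\e$ and $\|\partial_t\bar\rho\|_2\lesssim\sqrt D$.

Suppose that $D+A\le K$. The endpoints of $I$ contribute to $\partial_t\bar\rho$ their velocities multiplied by $O(\e+\sqrt Q)$. Apart from this, both integrals in \eqref{b17} are integrals of $-\partial_tv$ against a kernel. Let $j$ be the Jacobian of $(\theta,y)\mapsto\gamma+yn$, which equals $(n\cdot\nu)\,ds/d\theta$ on $\Gamma$. The first kernel is $\mathbf 1_I\Psi'(v)\varphi/j$. The second is $c_0^{-1}\chi v_z$ times the value of $\varphi/j$ at the foot of the normal. Since $c_0\Psi'(q)=q'$, \eqref{b5} shows that they differ by $O(\e^{-0.01}(\e+\sqrt Q))\|\varphi\|_{C^1}$, on a strip of width $O(l_\e)$. As $\|\partial_tv\|_{L^2(\Omega)}\lesssim\e^{-1/2}$, we obtain \eqref{b17}.
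\end{proof}

\subsection{The energy functional}\label{sec:tef}

Let $\cA(\rho)$ be the area of the negative phase, a quadratic functional of $\rho$, and let $w:=(n\cdot\nu)^2ds/d\theta$. We mark quantities attached to $\Gamma^*$ with a star and regard them as functions of $\theta$. With $u^*:=\partial_t\rho^*$ and $\cG:=\cW-\lambda^*\cA$, equation \eqref{a5} reads $w^*u^*=-\cG'(\rho^*)$. Given a large constant $M$ and $\rho^*=\rho^*(t')$, where $t'$ need not be the current time, define
$$
r:=\rho-\rho^*\,,\qquad N:=\|h-\kappa^*\|_2\,,\qquad\cR:=E-\cW(\rho^*)+\int w^*u^*r\,d\theta+M\|r\|_2^2\,.
$$
Conservation of the mean and \eqref{b10} give $\cA(\rho)=\cA(\rho^*)+O(\e)$. Hence
\begin{equation}\label{b18}
|\cA'(\rho^*)r|\lesssim\|r\|_2^2+\e\,.
\end{equation}

\begin{lemma}\label{le:b6}
At regular times, with $C$ independent of $M$,
$$
\Big(\frac12-\frac CM\Big)N^2+\|r\|_2^2\le\cR+\int(\kappa-h)\kappa^*ds+C\big(\|r\|_\infty\|m\|_1+\|m\|_1^{1.9}+\e^{0.6}\big)\,.
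$$
\end{lemma}

\begin{proof}
Write $\frac12\|h\|_2^2=\frac12N^2-\int(\kappa-h)\kappa^*ds+\mathcal F(\rho)$, with $\mathcal F(\rho):=\int(\kappa\kappa^*-\frac12\kappa^{*2})\,ds$. The functionals $\mathcal F$ and $\cW$ have the same value and the same differential at $\rho^*$. Since $\kappa\,ds$ is the differential of the tangent angle, an integration by parts shows that $\mathcal F$ involves only $\rho$ and $\rho'$. Together with \eqref{b18}, this gives
$$
\mathcal F(\rho)=\cW(\rho^*)-\int w^*u^*r\,d\theta+O(\|r\|_{H^1}^2+\e)\,.
$$
By \eqref{b11},
\begin{equation}\label{b19}
|r''|\lesssim|h-\kappa^*|+m+\mathsf e+|r|+|r'|\,.
\end{equation}
Inserting this in $\|r'\|_2^2=-\int rr''$, we find $\|r'\|_2^2\lesssim\|r\|_2(N+\|\mathsf e\|_2+\|r\|_2)+\|r\|_\infty\|m\|_1$. We conclude by Corollary~\ref{co:b4} and Young's inequality.
\end{proof}

We shall often be in the situation where
\begin{equation}\label{b20}
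\vartheta\le\e^{1/20}\quad\text{wherever }g\le\e^{2/3}\,.
\end{equation}
In general $g/2\le(1-C\sup\vartheta^2)\,g\le d\le g$, the supremum being taken within distance $g$. With $g_\e:=\frac\e2\log(96/\e)$, condition \eqref{b20} therefore implies that, on both arcs,
\begin{equation}\label{b21}
4m=(1+o(1))\,e^{-2(g-g_\e)/\e}+O(\e^{10})\,.
\end{equation}

\begin{lemma}\label{le:b7}
At a regular time, on every arc $I\subset\Gamma$ of length $l\ge\e$,
\begin{equation}\label{b22}
\sup_I|h-\kappa^*|\lesssim\frac N{\sqrt l}+l^{3/2}\sqrt D+(l+\omega_\infty^{0.9})A+\int_I\Big(\frac l\e(1+\vartheta\omega^{0-})+\omega^{0-}\Big)ma\,ds\,.
\end{equation}
If \eqref{b20} holds, $N^2+\|m\|_1\le K\sqrt\e$, and $D\le K\e^{-3/2}$, then $A\le C(K)$.
\end{lemma}

\begin{proof}
A solution of $\xi''=f+f_1'$ on $I$ satisfies $\sup|\xi|\lesssim l^{-1/2}\|\xi\|_2+l\|f\|_1+\|f_1\|_1$. Apply this to $\xi=h-\kappa^*-f_2$, using \eqref{b12}-\eqref{b14} and $\int a^3\lesssim A$. This gives \eqref{b22}. Under the additional assumptions, take $l=\eta'\sqrt\e$. Then \eqref{b15} and \eqref{b22} yield $A\le C(K,\eta')+C(\eta'K+o(1))A$, and we choose $\eta'$ small.
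\end{proof}

\section{The Toda functional}\label{sec:to}

For $G\in H^2_{\rm loc}(\RR)$ we write, in this section only,
$$
p:=G'\,,\qquad B:=e^{-G}\,,\qquad H:=G''-B\,,\qquad P:=\sqrt{p^2+2B}\,,
$$
and we consider
$$
\cE(G):=\int_\RR\Big(\frac12(H-1)^2-B\Big)d\xi\,.
$$
Its $L^2$-gradient is $f:=H''+BH$. Direct differentiation gives
\begin{equation}\label{c1}
PP'=pH\qquad\text{and}\qquad\cH'=pf\,,\quad\text{where }\cH:=pH'-\tfrac12H^2-BH\,.
\end{equation}

\begin{lemma}\label{le:c1}
Assume that $f=0$ and $\cH=-1/2$ on $[\xi_1,\xi_2]$, that $H<-1$ in the interior, and that $H=-1$ at both ends. Then
$$
P(\xi_1)+P(\xi_2)\le\int_{\xi_1}^{\xi_2}\frac{H^2+1}2\,d\xi\,.
$$
\end{lemma}

\begin{proof}
The equations $p'=B+H$, $H''=-BH$, and $pH'=BH+(H^2-1)/2$ imply
$$
(pH+2H')'=\frac{3H^2-1}2\,,\qquad\Big(\frac pH\Big)'=\frac12\Big(1+\frac1{H^2}\Big)\,.
$$
At both ends $pH'=-B<0$, while $H'(\xi_1)\le0\le H'(\xi_2)$. Hence, at $\xi_2$, we have $p/H=|p|$ and $pH+2H'=P^2/|p|$. At $\xi_1$ the same holds with the opposite signs. By the Cauchy-Schwarz inequality,
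$$
\big(P(\xi_1)+P(\xi_2)\big)^2\le\int_{\xi_1}^{\xi_2}\frac{3H^2-1}2\,d\xi\ \int_{\xi_1}^{\xi_2}\frac12\Big(1+\frac1{H^2}\Big)d\xi\,.
$$
Let $Z$ be the mean of $H^2-1$ over the interval. The function $|H|-1$ is concave and nonnegative, so its maximum is at most twice its mean, hence at most $Z$. Therefore $H^{-2}\le1-(H^2-1)/(1+Z)^2$. It remains to observe that
$$
(2+3Z)\Big(2-\frac Z{(1+Z)^2}\Big)=(2+Z)^2-\frac{Z^4}{(1+Z)^2}\le(2+Z)^2\,.\qedhere
$$
\end{proof}

\begin{lemma}\label{le:c2}
For every $\alpha>0$ there is $c>0$ with the following property. Let $\Sigma\ge1$, and assume that
$$
\|H-1\|_2^2\le\Sigma\,,\qquad\alpha|p|\le\Sigma+|\xi|\,,\qquad B\le e^{-\alpha\xi^2}\ \text{ for }|\xi|\ge\Sigma\,,\qquad\cE(G)\le-\alpha\,.
$$
Then $\|f\|_2^2\ge c\,\Sigma^{-3}$.
\end{lemma}

\begin{proof}
The integrand of $\cE$ equals $\frac12(H^2+1)-p'$. Since $|p|\le P$ and $|P'|\le|H|$, for all $\xi_1\le\xi_2$ we have
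\begin{equation}\label{c2}
\cE(G)\ge\int_{\xi_1}^{\xi_2}\frac{H^2+1}2-P(\xi_1)-P(\xi_2)+\int_{\RR\setminus[\xi_1,\xi_2]}\frac{(|H|-1)^2}2\,.
\end{equation}
In particular,
\begin{equation}\label{c3}
2P\ge\alpha+\tfrac12\big\||H|-1\big\|_2^2\quad\text{everywhere}\,.
\end{equation}

Suppose that $\Sigma^3\|f\|_2^2\to0$ along a sequence. Choose $R$ with $R/\Sigma\to\infty$ and $R^3\|f\|_2^2\to0$. On $R/2\le|\xi|\le R$ we have $R^2B\to0$, and interpolation gives $H=1+o(1)$ and $H'=o(1/R)$ there. By \eqref{c1}, $\cH\to-1/2$ uniformly on $[-R,R]$.

If $H>0$ on $[-R,R]$, then $H''\le f$ and so $H\ge1-o(1)$ there. Integrating $BH=f-H''$ gives $\int B\to0$, which contradicts $\cE(G)\le-\alpha$. Hence $H$ has zeros, and $pH'=\cH<0$ at each of them. The zeros are thus simple, and $p$ has opposite signs at the two ends of a component of $\{H<0\}$. After a translation, $p(0)=0$ and $H(0)<0$. The value of $\cH$ then gives
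\begin{equation}\label{c4}
H(0)=-B(0)-\sqrt{B(0)^2+1+o(1)}\,,\qquad2B(0)=P_0^2\,,
\end{equation}
where $P_0:=P(0)\ge\alpha/2$.

Consider $\tilde G(\xi):=G(\xi/P_0)+2\log P_0$, for which $\tilde H=P_0^{-2}H(\cdot/P_0)$, $\tilde P(0)=1$, and $\|\tilde f\|_2\to0$. By \eqref{c3}, $\int_{-l}^l\tilde H^2\le8P_0^{-2}+4lP_0^{-4}$ for every $l$. So $\tilde P$ and $\tilde G$ are locally bounded, and $\tilde H$ is bounded in $H^2_{\rm loc}$. If $P_0\to\infty$, then $\tilde H\to0$ locally uniformly, whereas $\tilde H(0)\le-1$ by \eqref{c4}. Thus $P_0$ is bounded.

A subsequence therefore converges locally to a solution on $\RR$ with $f=0$, $\cH=-1/2$, $H(0)<-1$, and $|H|-1\in L^2$. The component $(\xi_1,\xi_2)$ of $\{H<-1\}$ containing $0$ is bounded, because $|H|-1$ is positive, concave, and square integrable on it. Lemma~\ref{le:c1} and \eqref{c2} now give $\liminf\cE(G)\ge0$, a contradiction.
\end{proof}

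\section{Existence and convergence}\label{sec:ex}

\subsection{Before the collision}\label{sec:bc}

Choose $\delta_2<\min\{T,\delta_1/3\}$ so that $\|\rho^*(t)-\rho^\circ\|_2\le\delta_1/2$ for $|t-T|\le\delta_2$. We may assume that, for these times, $|\partial_x^2g^*-k|\le k/4$ and $\partial_tg^*<0$ in the box. By compactness, $[0,T-\delta_2]$ is covered by finitely many intervals on which Lemma~\ref{le:b5} applies in the same way with an embedded reference curve.

Fix a small $\eta_1\in(0,1/8)$. Let $t_1$ be the first regular time at which $\max m\ge\eta_1$, or $t_1:=T+\delta_2$ if there is none before. Let $t_0$ be the supremum of the regular times in $[0,t_1)$, and put $g_0:=g(\cdot,t_0)$.

\begin{lemma}\label{le:d1}
For small $\e$, \eqref{H} holds on $[0,T+\delta_2]$. For every large $M$ and all regular $t\le t_0$ we have, with $\rho^*=\rho^*(t)$,
\begin{equation}\label{d1}
\cR\le C(M)\,\e^{0.6}\,,\qquad N^2+\|r\|_{H^2}^2+\|m\|_1\lesssim\eta_1\sqrt\e\,.
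\end{equation}
Moreover, $t_1-t_0\lesssim\e^{5/2}$ and $\max m(t_1)\ge\eta_1$. A minimum point $x_0$ of $g_0$ satisfies
\begin{equation}\label{d2}
\begin{gathered}
|x_0|+|t_0-T|\lesssim\e^{1/4}\,,\qquad g_0(x_0)\ge g_\e\,,\\
|g_0'-k(x-x_0)|\le\frac k2|x-x_0|+C\sqrt\e\,.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We argue on the last time interval, assuming that $\cR\le C(M)\e^{0.6}$ at a regular time at its beginning. The earlier intervals are treated in the same way, with $m=0$. Initially $\cR=O(\e)$. The bound survives a change of reference curve at a regular time, since $\|r\|_{H^2}^2\le C(M)\e^{0.6}$ there by \eqref{d3} below, and $\cR=E-\cW(\Gamma)+O(\|r\|_{H^2}^2+\e)$ for either reference. Lemma~\ref{le:b5} then provides \eqref{H} on each interval in turn.

Let $\bar\cR=\cR+O(\e)$ be obtained by replacing $\rho$ with $\bar\rho$ in $\cR$. By continuity we may assume that $\bar\cR\le\e^{0.55}$.

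\emph{Step 1: regular times.} As $m\le\eta_1$, Lemma~\ref{le:b6} and \eqref{b19} give
\begin{equation}\label{d3}
N^2+\|r\|_{H^2}^2\lesssim\bar\cR_++\|m\|_1+\e^{0.6}\,.
\end{equation}
If $\bar x$ is a minimum point of $g$, then $g(x)\ge g(\bar x)+\frac k4(x-\bar x)^2$ for $|x-\bar x|\ge C\|r''\|_2^2$. Since $d\ge g/2$, we obtain $\|m\|_1\lesssim\eta_1(\|r''\|_2^2+\e^{1/3})$, and so $\|r\|_{H^2}\lesssim\e^{1/6}$. Now $g>0$ and \eqref{a6} force $t-T\lesssim\|r\|_\infty$. It follows that $x^2+|t-T|\lesssim\e^{1/6}$ wherever $g\le\e^{2/3}$. Hence \eqref{b20} and \eqref{b21} hold. They improve the previous bound to $\|m\|_1\lesssim\eta_1(\|r''\|_2^2+\sqrt\e)$, which proves the second part of \eqref{d1}.

\emph{Step 2: the derivative of $\bar\cR$.} By Lemma~\ref{le:b5}, $\bar\cR'\le-D+C(M)(1+\sqrt D)$. It is therefore enough to consider times at which $D\le C(M)$. There Lemma~\ref{le:b7} gives $A\lesssim1$. With $l=\sqrt\e$ it also gives $|h-\kappa^*|\lesssim\sqrt{\eta_1}+o(1)$. Thus $\rho''$ is bounded, $\omega_\infty\lesssim\e$, and $H\ge k/2$ in the box if $\eta_1$ is small.

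In the rest of this step constants may depend on $M$. From \eqref{b14}, \eqref{b17}, \eqref{b18}, and $w^*u^*=-\cG'(\rho^*)$ we obtain
\begin{equation}\label{d4}
\bar\cR'\le-\int(wu-w^*u^*)\,u-\cG''(\rho^*)(u^*,r)+2M\int r\,(u-u^*)+C(\|r\|_2^2+\e^{0.7})\,.
\end{equation}
Put $\xi(\rho):=V^*/(n\cdot\nu)$, so that $\xi(\rho^*)=u^*$, and
$$
\Theta(\rho):=\int\Big(\kappa\,\partial_s^2V^*+\frac12\kappa^3V^*-\lambda^*V^*\Big)ds=\cG'(\rho)\,\xi(\rho)\,.
$$
The integrand is a smooth function of $(\theta,\rho,\rho',\rho'')$, and Taylor's formula gives
$$
\Theta(\rho)=\cG''(\rho^*)(u^*,r)-\int w^*u^*\xi(\rho)\,d\theta+O(\|r\|_{H^2}^2)\,.
$$
On the other hand, we test \eqref{b12} with $V^*$. By \eqref{b11}, \eqref{b13}, and \eqref{b20},
$$
\int wu\,\xi(\rho)\,d\theta=(\lambda-\lambda^*)\int V^*ds-\Theta(\rho)-\int\frac{2m}\e HV^*ds+o\Big(\frac{\|m\|_1}\e\Big)+O(\e^{0.7})\,.
$$
Here $|\int_\Gamma V^*ds|\lesssim\|r\|_{H^1}$. Testing \eqref{b12} and \eqref{a5} with a bump function outside the box gives $|\lambda-\lambda^*|\lesssim\|u-u^*\|_2+\|r\|_{H^2}+\e^{0.7}$. The interaction has a favourable sign: by \eqref{b21}, $H\ge k/2$, and $V_1^*+V_2^*<0$ at the contact,
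$$
\int\frac{2m}\e HV^*ds\le-\frac c\e\|m\|_1+\e\,.
$$
We use the last two identities to eliminate $\cG''$ from \eqref{d4}. The leading term becomes $-\int(wu-w^*u^*)(u-u^*)$, which absorbs all the terms containing $\|u-u^*\|_2$. By \eqref{d3},
$$
\bar\cR'\le C(\|r\|_{H^2}^2+\e^{0.7})-\frac c{2\e}\|m\|_1\le C(\bar\cR_++\e^{0.6})\,.
$$
Gronwall's lemma closes the continuity argument and proves \eqref{d1}.

\emph{Step 3: the time $t_0$.} This time is regular, so $t_0-T\lesssim\|r\|_\infty\lesssim\e^{1/4}$. No time in $(t_0,t_1)$ is regular, so $t_1-t_0\lesssim\e^{5/2}$. Thus $t_1<T+\delta_2$, $\max m(t_1)\ge\eta_1$, and $\min g(t_1)\lesssim\e|\log\e|$. By \eqref{b16} and the bound on $\rho'$, $\min g_0\lesssim\e^{5/6}$. Then \eqref{a6} and \eqref{d1} give $T-t_0\lesssim\e^{1/4}$. The rest of \eqref{d2} follows from $g_0'(x_0)=0$, \eqref{d1}, and \eqref{b21}.
\end{proof}

\subsection{The collision}\label{sec:co}

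From now on we freeze $\rho^*:=\rho^*(t_0)$. For $t\ge t_0$ we set
$$
\sigma:=(\e^2+t-t_0)^{1/4}\,,\qquad\cL:=E(t_0)-E(t)\,.
$$
In the next three lemmas we consider sequences $\e\to0$ and times $t\ge t_0$ along which $\sigma\to0$. The constants do not depend on the sequence, and the assertions hold for all but finitely many of its terms.

\begin{lemma}\label{le:d2}
There is $R>0$ such that, at regular times and in the box,
\begin{gather}
N^2+\|m\|_1+\cL\lesssim\sigma\,,\qquad m\lesssim e^{-c(x-x_0)^2/\e}\ \text{ for }|x-x_0|\ge R\sigma\,,\label{d5}\\
|g'-k(x-x_0)|\le\frac k2|x-x_0|+C\sigma\,,\qquad|g-g_0|\lesssim\sigma^2+(x-x_0)^2\,,\label{d6}\\
\vartheta\lesssim\sqrt\sigma+|x-x_0|\,,\qquad\omega_\infty\lesssim\sigma^{1.3}\,.\label{d7}
\end{gather}
Moreover, for every fixed $R'$,
\begin{equation}\label{d8}
\frac12\int_{|x-x_0|\le R'\sigma}(H-k)^2dx-k\int(m_1+m_2)\,dx\le-2\cL+o(\sigma)\,.
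\end{equation}
\end{lemma}

\begin{proof}
By \eqref{b16},
\begin{equation}\label{d9}
\|\rho(t)-\rho(t_0)\|_2\lesssim\sigma^2\sqrt\cL+\e^{3/2}\,.
\end{equation}
Hence $\|r\|_{C^1}\lesssim\e^{1/16}+\sqrt\sigma$ and, for each fixed $M$, $\cR\le-\cL+o(\sigma)$. Lemma~\ref{le:b6} gives $N^2+\cL\lesssim\sigma Z$, where $Z:=1+\|m\|_1/\sigma$. Also $\|\mathsf e\|_2^2\lesssim\sigma Z$.

Let $l\ge\sigma$ be the least number such that $g-g_0\ge-\frac k{10}(x-x_0)^2$ for $|x-x_0|\ge l$. Then $l\to0$. For such $x$, \eqref{d2} gives $g\ge g_\e+\frac k{10}(x-x_0)^2-C\e$, and therefore $m\lesssim e^{-c(x-x_0)^2/\e}$. Indeed, if $|x-x_0|\ge\e^{1/3}$ it suffices to use $d\ge g/2$. Otherwise $\sigma\le\e^{1/3}$, the slopes are $O(\e^{1/16})$, and $d\ge(1-C\e^{1/8})g$.

On the two intervals $l\le|x-x_0|\le l+\sigma$, we have $\|g''-g_0''\|_2\lesssim\sqrt{\sigma Z}$ by \eqref{b11} and \eqref{d1}, and $\|g-g_0\|_2\lesssim\sigma^{5/2}\sqrt Z$ by \eqref{d9}. Interpolation gives $|g-g_0|\lesssim\sigma^2\sqrt Z$ and $|g'-g_0'|\lesssim\sigma\sqrt Z$ there. The minimality of $l$ then implies $l\lesssim\sigma Z^{1/4}$. Integrating $\kappa\ge m/2+h-C\mathsf e$ on both arcs over $|x-x_0|\le l$, we find
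$$
\|m\|_1\lesssim\sigma\sqrt Z+l+\sqrt{l\sigma Z}\lesssim\sigma Z^{5/8}\,.
$$
Hence $Z\lesssim1$, which is \eqref{d5}. Integrating \eqref{b19} from $x_0+l$ gives \eqref{d6}. Inequality \eqref{b19} also gives $\|r\|_{C^1}\lesssim\sqrt\sigma$, and \eqref{d7} follows from this, \eqref{d2}, and \eqref{b15}.

Where $m\ge\e^4$ we have $\omega\lesssim Q+\sqrt\e\lesssim Q^{1/10}$, so the other arc is within the range of the Fermi coordinates. On this set the projection onto the other arc is injective, has derivative $1+o(1)$, and does not increase $d$. Consequently $\int m_1=\int m_2+o(\sigma)$. For later use we note that, on the same set,
\begin{equation}\label{d10}
\partial_xd=(1+o(1))\,g'+O(\omega^{1-})=(1+o(1))\,g'+o(\sigma)\,.
\end{equation}
Since $\eta'$ is arbitrary in \eqref{b11} and $\|\mathsf e\|_2=o(\sigma)$, we get $\int(\kappa-h)\kappa^*ds=\frac k2\int(m_1+m_2)\,dx+o(\sigma)$. Finally, $N^2\ge\frac12\int_{|x-x_0|\le R'\sigma}(H-k)^2dx-o(\sigma)$. As $M$ is arbitrary, Lemma~\ref{le:b6} gives \eqref{d8}.
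\end{proof}

\begin{lemma}\label{le:d3}
There is $c_1>0$ such that, for every fixed $K\ge2$ and small $\e$, we have $\cL\ge c_1\sigma$ at the time when $\sigma=K\sqrt\e$.
\end{lemma}

\begin{proof}
At $t_1$ we have $\sigma\le2\sqrt\e$ and $\max m\ge\eta_1$. Thus \eqref{d5} and \eqref{d6} show that $g_0(x_0)\le g_\e+C\e$.

Consider regular times with $\sigma/\sqrt\e\to\Sigma<\infty$. Then \eqref{b20} holds. Along a subsequence, the functions $2\big(g(x_0+\sqrt\e\,\xi)-g_\e\big)/\e$ converge locally uniformly to some $G$. By \eqref{b21} and \eqref{b11}, $4m_i\to e^{-G}$ and $2H\rightharpoonup\mathsf H:=G''-e^{-G}$. Lemma~\ref{le:d2} gives
\begin{gather*}
\|\mathsf H-2k\|_2^2\lesssim\Sigma\,,\qquad|G'|\lesssim\Sigma+|\xi|\,,\qquad e^{-G}\lesssim e^{-c\xi^2}\ \text{ for }|\xi|\ge R\Sigma\,,\\
\int_\RR\Big(\frac12(\mathsf H-2k)^2-2k\,e^{-G}\Big)d\xi\le-8\liminf\frac\cL{\sqrt\e}\,.
\end{gather*}
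If $\e^{3/2}D$ is bounded, then so is $A$, by Lemma~\ref{le:b7}. We multiply \eqref{b12} by $\e$, pass to the limit on each arc, and add. The remainders vanish by \eqref{b13}, and we obtain
$$
\|\mathsf H''+e^{-G}\mathsf H\|_2^2\lesssim\liminf\e^{3/2}D\,.
$$

We claim that $\cL(t_0+\e^2)\gtrsim\sqrt\e$. Otherwise there are times in $[t_0,t_0+\e^2]$ with $\e^{3/2}D\to0$ and $\cL=o(\sqrt\e)$. By \eqref{d9}, they produce the same limit $G$ as the time $t_0$. Thus $\mathsf H''=-e^{-G}\mathsf H$, while $e^{-G}\le4\eta_1$ and $\|\mathsf H-2k\|_2^2+\int e^{-G}\lesssim\eta_1$ by \eqref{d1}. For small $\eta_1$, it follows that $\mathsf H$ is positive and strictly concave on $\RR$, which is impossible.

The substitution $G\mapsto G(\cdot/\sqrt{2k})+\log(2k)$ normalizes $2k$ to $1$. By the claim, Lemma~\ref{le:c2} applies to every limit of regular times $t\ge t_0+\e^2$, with a fixed $\alpha$ and with $C\Sigma$ in place of $\Sigma$. Hence $D\ge c\sigma^{-3}$ whenever $t\ge t_0+\e^2$ and $\sigma\le K\sqrt\e$, with $c$ independent of $K$. Since $\cL'=D$ and $\sigma'=\sigma^{-3}/4$, the lemma follows by integration.
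\end{proof}

\begin{lemma}\label{le:d4}
Let $\alpha>0$, and consider regular times with $\sigma/\sqrt\e\to\infty$ and $\cL\ge\alpha\sigma$. Then there is $x_c=x_0+O(\sigma)$ such that, with $Y:=\sigma(x-x_c)/\e$ and constants depending on $\alpha$,
\begin{gather}
g(x_c)=\e\log(1/\sigma)+O(\e)\,,\qquad g'\sgn Y\gtrsim\sigma\ \text{ for }|Y|\ge C\,,\label{d11}\\
Q\lesssim\sigma^2e^{-c|Y|}\ \text{ on }\Gamma\,,\qquad A\lesssim1+\sigma^{3/2}\sqrt D\,.\label{d12}
\end{gather}
Moreover, $D\ge c_2\sigma^{-3}$, where $c_2>0$ does not depend on $\alpha$.
\end{lemma}

\begin{proof}
\emph{Step 1: there is a single crossing.} Use the variable $\xi=(x-x_0)/\sigma$ on $[-R',R']$, with $R'>R$ large, and put
$$
p:=\frac{g'}\sigma\,,\qquad P^2:=p^2+\frac\e{\sigma^2}(m_1+m_2)\,.
$$
By \eqref{b11}, $p_\xi=H+m_1+m_2+o(1)$ in $L^1$. Together with \eqref{d10}, this gives $(P^2)_\xi=2pH+o(1)$ in $L^1$. Hence $|P(\xi_2)-P(\xi_1)|\le\int_{\xi_1}^{\xi_2}|H|+o(1)$ for $\xi_1\le\xi_2$, and $P\lesssim1$. For every $\xi_0\in[-R',R']$, \eqref{d5} and \eqref{d8} now yield
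$$
-2\alpha+o(1)\ge\int_{-R'}^{R'}\frac{H^2+k^2}2\,d\xi-k\big(p(R')-p(-R')\big)\ge-2kP(\xi_0)-o(1)\,.
$$
So $P\ge2p_0-o(1)$, where $p_0:=\alpha/(2k)$.

It follows that $m_1+m_2\ge p_0^2\sigma^2/\e$ wherever $|p|\le p_0$. By \eqref{b11}, the increment of $p$ over an interval of length $l$ on which $|p|\le p_0$ is at least $cl\sigma^2/\e-C\sqrt l$. Such an interval thus has length $O(\e/\sigma^2)$, and $p$ decreases on it by at most $o(1)$. By \eqref{d6}, $\pm p\ge p_0$ for $\pm\xi\ge R'$. Therefore $p$ passes once from $-p_0$ to $p_0$, and $|p|\ge p_0/2$ before and after this passage.

Let $x_c$ be a zero of $g'$. There $Q_1+Q_2\simeq\sigma^2$. We have $d\ge(1-C\sigma)g$ for $|x-x_c|\le\sqrt\sigma$ by \eqref{d7}, and $d\ge g/2$ elsewhere. This gives \eqref{d11} and the bound on $Q$. Since $\omega\ge Q$, we deduce, with a smaller $c$, that
\begin{equation}\label{d13}
\frac m\e(\vartheta+\omega^{1/10})\,\omega^{0-}\lesssim\frac{\sigma^{2.1}}{\e^2}e^{-c|Y|}\,,\qquad m\,\omega^{0-}\lesssim\frac{\sigma^{3/2}}\e e^{-c|Y|}\,.
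\end{equation}

\emph{Step 2: the bound on $A$.} Put $A_0:=1+\sigma^{3/2}\sqrt D$. By \eqref{b22} with $l=\sigma$, $|h|\lesssim A_0+o(A)$ on $\Gamma$ outside $\{|x-x_c|\le\sigma/4\}$. Parametrize each of the four half-arcs issuing from $x=x_c$ by arclength $s\in[0,\sigma]$. We integrate \eqref{b12} twice and write
\begin{equation}\label{d14}
h(s)=h_{\rm reg}(s)+\int_s^\sigma(s'-s)F(s')\,ds'-\int_s^\sigma f_1\,ds'+f_2(s)\,.
\end{equation}
Here $F$ collects $-2mH/\e$ and the part of $f_0$ bounded by the first term in \eqref{b13}, so that $|F|\lesssim(\sigma/\e)^2e^{-c|Y|}a$. The other terms of \eqref{b12} give $\sigma\|h_{\rm reg}''\|_1\lesssim A_0+o(A)$. The last two terms of \eqref{d14} are $o(A_0+A)$. Using the bound on $h$ for $s\ge\sigma/2$, we obtain
\begin{equation}\label{d15}
|h_{\rm reg}|+\sigma|h_{\rm reg}'|\lesssim A_0+o(A)\quad\text{on }[0,\sigma]\,.
\end{equation}

Let $\varpi:=\exp\big(K\int_{|Y|}^\infty ye^{-cy}dy\big)$ in the box and $\varpi:=1$ outside, and put $A_1:=\sup|h|/\varpi$. For fixed $K$ this weight is bounded and varies more slowly than the envelopes. Thus $a\lesssim1+A_1\varpi$ by \eqref{b15}, and the first integral in \eqref{d14} is $O(1+A_1\varpi/K)$. Consequently $A_1\lesssim A_0+o(A)+A_1/K$. Fixing $K$ large, we get $A\lesssim A_0$.

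\emph{Step 3: dissipation.} We may assume that $\sigma^3D\le1$, so that $A\lesssim1$. In the variable $(x-x_c)/\sigma$, a subsequence of $H$ converges weakly to a function $H_\infty$. By \eqref{d5} and \eqref{b12},
$$
\|H_\infty-k\|_{L^2(\RR)}\le C\,,\qquad\|H_\infty''\|_{L^2(\RR_\pm)}^2\le C\liminf\sigma^3D\,,
$$
with $C$ independent of $\alpha$.

In the variable $Y$, the functions $2g/\e-\log(96/\sigma^2)$ converge to an even solution of $G''=e^{-G}$. By \eqref{b12} and \eqref{d13}, $H$ converges weakly to a bounded solution of $\mathsf H''+e^{-G}\mathsf H=0$. This equation has the solutions $G'$, which is odd and bounded, and $YG'-2$, which is unbounded. Hence $\mathsf H$ is odd.

By \eqref{d14} and \eqref{d15}, $\mathsf H(\pm\infty)=H_\infty(0\pm)$. So $H_\infty(0+)=-H_\infty(0-)$, and one of these two values differs from $k$ by at least $k$. On the corresponding half-line, $k^4\lesssim\|H_\infty-k\|_2^3\,\|H_\infty''\|_2$. This bounds $\sigma^3D$ from below independently of $\alpha$.
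\end{proof}

\begin{corollary}\label{co:d5}
There are $K$ and $\sigma_0>0$ such that, for small $\e$ and $K\sqrt\e\le\sigma\le\sigma_0$, we have $\cL\gtrsim\sigma$. At regular times in this range, \eqref{d5}-\eqref{d7} and \eqref{d11}-\eqref{d13} hold.
\end{corollary}

\begin{proof}
We may assume $c_2\le1$. Fix $\alpha<\min\{c_1,4c_2\}$. Arguing by contradiction, we find $K\ge2$ and $\sigma_0$ such that these estimates and $D\ge c_2\sigma^{-3}$ hold at all regular times with $K\sqrt\e\le\sigma\le\sigma_0$ and $\cL\ge\alpha\sigma$. The bound on $D$ is trivial at the other times. Thus $\cL-\alpha\sigma$ is increasing as long as it is nonnegative. By Lemma~\ref{le:d3}, it is positive when $\sigma=K\sqrt\e$.
\end{proof}

\subsection{The crossing}\label{sec:cr}

Let $\delta<\min\{\delta_2,\sigma_0^4\}$ be small. For fixed $t\in(T,T+\delta]$, the scale $\sigma$ now tends to $(t-T)^{1/4}>0$ as $\e\to0$.

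\begin{lemma}\label{le:d6}
Let $t\in(T,T+\delta]$. Consider a sequence $\e\to0$ along which $D(t)$ is bounded, $\rho(t)$, $x_c$, and $\lambda$ converge, and $V$ converges weakly. Then the limit curve, glued crosswise at $x_c$, is of class $H^4$. The limits satisfy $V=\lambda-\kappa_{ss}-\kappa^3/2$, and $E(t)$ converges to the energy $\cW$ of the limit curve.
\end{lemma}

\begin{proof}
By \eqref{d12} and \eqref{b14}, $A$ and $\|b\|_2$ are bounded. Away from $x_c$, $m$ is exponentially small. There \eqref{b11} and \eqref{b12} show that $h$ converges locally uniformly to the limit curvature, and that $V=\lambda-\kappa_{ss}-\kappa^3/2$ in the limit. Hence the four half-arcs are of class $H^4$ up to $x_c$, where they meet by \eqref{d11}. Let $\tau_j$, $\nu_j$, and $\kappa_j$ be their outgoing tangents, normals, and curvatures at this point. Let $\mathbf F_j$ be the values there of $\mathbf F:=\kappa_s\nu+\frac12\kappa^2\tau$.

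We use again the stretched variables, centred at the crossing. Then $\sa\lesssim\e$, $\sbb\lesssim\e^{5/2}$, and $Q^\sharp\lesssim e^{-c\sigma|X|}$. By \eqref{b4}, $\|\psi\|_2^2=o(\e)$ over the whole domain. Thus $E=\frac12\|h\|_2^2+o(1)$ in the original variables, which gives the convergence of the energy.

\emph{Step 1: balance laws.} For a constant vector $\mathbf e$ and a test function $\Phi$,
\begin{align*}
\int\mu\,\Phi\,\partial_{\mathbf e}v&=\int\partial_{\mathbf e}v\,\nabla v\cdot\nabla\Phi-\Big(\frac12|\nabla v|^2+W(v)\Big)\partial_{\mathbf e}\Phi\,,\\
\e^{-2}\int(\Lambda-\partial_tv)\,\Phi\,\partial_{\mathbf e}v&=-\e^{-2}\int\frac12\mu^2\partial_{\mathbf e}\Phi+2\mu\,\nabla\Phi\cdot\nabla\partial_{\mathbf e}v+\mu\,\partial_{\mathbf e}v\,\Delta\Phi\,.
\end{align*}
Let $\varphi\in C_c^\infty([0,l);[0,1])$ be equal to $1$ near $0$. Take $\Phi=\varphi(\e s)$ in the tubes of the four half-arcs and $\Phi=1$ near the crossing, and cut it off at distance $4|\log\e|$ from $\Gamma$. Both left-hand sides are then $O(\sqrt l)$.

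On the strip where the last cut-off varies, $|\mu|\lesssim\e^{5/2}$ by \eqref{b2} and $[v-\sgn v]_{C^2}\lesssim\e+Q^\sharp$. This strip does not contribute in the limit. Where $\varphi'\ne0$, we have $v=q(z)+O(\e^{1.9})$ in $C^2$ and $\mu=hq'(z)+O(\e^{1.9})$, and the term $\kappa'z\Phi_s$ in $\Delta\Phi$ cancels to leading order by parity. The right-hand sides therefore converge to $-c_0\sum\int\mathbf e\cdot\tau\,\varphi'\,ds$ and to
$$
-c_0\sum\int\Big(\kappa\,\mathbf e\cdot\nu\,\varphi''-\frac32\kappa^2\,\mathbf e\cdot\tau\,\varphi'\Big)ds=c_0\sum\int\mathbf e\cdot\mathbf F\,\varphi'\,ds\,,
$$
the sums running over the four half-arcs. Letting $l\to0$, we get $\sum\tau_j=0$ and $\sum\mathbf F_j=0$. Four unit vectors with sum zero are opposite in pairs. By \eqref{d11}, the upper half-arc on each side thus continues the lower one on the other side, and the two resulting $C^1$ branches are transversal.

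\emph{Step 2: continuity of the curvature.} Along a subsequence, $v$ converges locally to an entire solution $U$ of $\Delta U=W'(U)$. Likewise, $\mu/\e$ converges to a bounded solution $\xi_0$ of
\begin{equation}\label{d16}
-\Delta\xi+W''(U)\,\xi=0\,.
\end{equation}
The zero set of $U$ consists of two entire graphs, on which $\vartheta\lesssim\sqrt\sigma$ and $Q\lesssim\sigma^2e^{-c\sigma|x|}$.

For a bounded solution $\xi$ of \eqref{d16}, put $h^\xi:=\int\xi\zeta\,dz$. We repeat the proofs of \eqref{b3}, \eqref{b4}, and Lemma~\ref{le:b3} with $(U,\xi)$ in place of $(v,\mu)$. Now $\omega\simeq Q^\sharp$ and $\sbb=0$, the factor $\sa$ is replaced by $[\xi]_{H^2}^\sharp$, and the term in $\mu^2$ is absent from \eqref{b8}, so that everything is linear in $\xi$. We obtain $[\xi]_{H^2}\lesssim|h^\xi|^\sharp$ and $(h^\xi)''=F+f_1'+f_2''$, with
$$
|F|\lesssim\sigma^2e^{-c\sigma|x|}\,|h^\xi|^\sharp\,,\qquad|f_1|+|f_2|\lesssim\sigma^{3/2}e^{-c\sigma|x|}\,|h^\xi|^\sharp\,.
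$$
Being bounded, $h^\xi$ therefore has a limit at each of the four ends, and $(h^\xi-f_2)'-f_1$ tends to zero there.

We claim that $\xi=0$ if the two limits at $x=-\infty$ vanish. Let $\varpi$ solve $\varpi''=K\sigma^2e^{-c\sigma|x|}\varpi$ with $\varpi(-\infty)=1$. Then $0\le\varpi'/\varpi\le2K\sigma/c$, and this is at most $\beta$ for small $\sigma$. With $A_1:=\sup|h^\xi|/\varpi$ we thus have $|h^\xi|^\sharp\le A_1\varpi$. Two integrations from $-\infty$ give $A_1\le C(K^{-1}+\sqrt\sigma)A_1$. Fixing $K$ large and then $\delta$ small, we conclude that $A_1=0$.

By \eqref{d12}, the variation of the tangent of $\Gamma$ between the distances $R$ and $l/\e$ from the crossing is $O(e^{-c\sigma R}+l)$. So the normals at the ends of $U$ are the $\nu_j$, and for $\xi=\partial_{\mathbf e}U$ the four limits of $h^\xi$ are $\mathbf e\cdot\nu_j$. For $\xi=\xi_0$ they are the $\kappa_j$. Indeed, in \eqref{d14} the function $h_{\rm reg}$ is Lipschitz uniformly in $\e$, and the other terms are $O(e^{-c|Y|/2})+o(1)$.

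Choose $\mathbf e$ so that $\mathbf e\cdot\nu_j=\kappa_j$ on the two left ends. By the claim, $\xi_0=\partial_{\mathbf e}U$. Hence $\kappa_j\nu_j=(\mathbf e\cdot\nu_j)\nu_j$ on all four half-arcs, and the curvature vector is continuous along each branch.

The tangential parts in $\sum\mathbf F_j=0$ now cancel. Since the normals of the two branches are independent, the derivative of the curvature vector has no jump on either branch. The branches are therefore of class $H^4$.
\end{proof}

\subsection{Convergence}\label{sec:cv}

By \eqref{H} and \eqref{b16}, a subsequence of the graph functions converges uniformly in space and time to some $\rho^0$, and $\partial_t\bar\rho\rightharpoonup\partial_t\rho^0$ in $L^2$. By Lemma~\ref{le:d1}, $\rho^0=\rho^*(t)$ for $t\le T$. The convergence of $v_\e$ and the conservation of area follow from \eqref{b10}.

Let $t\in(T,T+\delta]$. Applying Corollary~\ref{co:d5} at regular times tending to $t$, we see that the limit gap $g^0$ vanishes at a point $x_c(t)=O((t-T)^{1/4})$ and that
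\begin{equation}\label{d17}
(t-T)^{1/4}|x-x_c(t)|\lesssim g^0(x,t)\lesssim(t-T)^{1/2}+x^2\,.
\end{equation}
In particular $x_c$ is continuous. We define $\hat\Gamma(t)$ by gluing the limit curve crosswise at $x_c(t)$, that is,
$$
y_1+y_2=\rho_1^0-\rho_2^0\,,\qquad y_1-y_2=\sgn(x-x_c(t))\,g^0\,.
$$
Approximating $g^0$ by $(g^0-l)_+$ with $l\searrow0$, we see that the graph function of $\hat\Gamma$ belongs to $H^1(T,T+\delta;L^2)$.

By Fatou's lemma, $D_*(t):=\liminf D(t)$ is integrable. Lemma~\ref{le:d6} thus shows that, for almost every $t$, $\hat\Gamma(t)$ is of class $H^4$ and has uniformly bounded energy. By \eqref{b14} and \eqref{d12}, $V^0:=-\kappa_{ss}-\kappa^3/2$ satisfies $\|V^0\|_2^2\lesssim1+D_*$ on $\hat\Gamma(t)$. By interpolation, the graph function is in $L^2(T,T+\delta;H^4)$, hence in $C([T,T+\delta];H^2)$.

Let $\varphi\in L^\infty(T,T+\delta;C^1(S))$ satisfy $\int\varphi/(n\cdot\nu)\,d\theta=0$ for each $t$, where $\nu$ is the limit normal. Put
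$$
I_\e(t):=\int\varphi\,\Big(\partial_t\bar\rho-\frac{V^0}{n\cdot\nu}\Big)d\theta\,.
$$
For fixed $K$ and almost every $t$, \eqref{b17} and Lemma~\ref{le:d6} show that every subsequence of $\mathbf 1_{\{D\le K\}}I_\e(t)$ has a further subsequence tending to zero. Moreover, $I_\e$ is bounded in $L^2(T,T+\delta)$, and $\{D>K\}$ has measure $O(1/K)$. Hence $\int I_\e\,dt\to0$. Therefore $(n\cdot\nu)\,\partial_t\rho^0-V^0$ depends on $t$ only, and $\hat\Gamma$ is a reconnected flow. By the uniqueness proved in Section~\ref{sec:un}, the whole family converges.

The functions $E$ are non-increasing. By Lemmas~\ref{le:b6}, \ref{le:d1}, and~\ref{le:d6}, each of their pointwise limits agrees almost everywhere with the continuous function $\cW(\Gamma^0(\cdot))$. So the convergence is uniform, after decreasing $\delta$ slightly. Corollary~\ref{co:d5} now gives \eqref{a7}.

It remains to prove \eqref{a8}. In the box, each branch $y=y_i$ satisfies
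$$
\frac{\partial_ty}{(1+y'^2)^{1/2}}=-\Big(\frac{y''}{(1+y'^2)^{5/2}}\Big)''-\frac52\Big(\frac{y'y''^2}{(1+y'^2)^{7/2}}\Big)'\pm\lambda\,.
$$
For $|x|\lesssim l$ and $t-T\lesssim l^4$, the bounds \eqref{d5} and \eqref{d7} give
$$
|y'|\lesssim\sqrt l\,,\qquad\int y''^2dx\lesssim l\,,\qquad\int_T^t\big(\|\partial_ty\|_2^2+\lambda^2\big)\lesssim l\,.
$$
Hence every limit as $l\to0$ of $l^{-2}(y_1-y_2)(lx,T+l^4t)$ solves $\partial_t\mathsf g+\partial_x^4\mathsf g=0$ with $\mathsf g(x,0)=\frac k2x|x|$, the convergence being locally in $C^1$ for each $t$. By \eqref{d17}, $\mathsf g$ has polynomial growth, so it is given by convolution with the biharmonic heat kernel $K_t$. In particular $\mathsf g$ is odd, and \eqref{d17} shows that $x_c(T+l^4)=o(l)$. Finally,
$$
\partial_x\mathsf g(0,1)=k\int_\RR|x|\,K_1(x)\,dx=\frac{2k}\pi\int_0^\infty\frac{1-e^{-\xi^4}}{\xi^2}\,d\xi=c_*k\,,
$$
which is \eqref{a8}.

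\section{Uniqueness}\label{sec:un}

Let $\rho^{(1)}$ and $\rho^{(2)}$ be the graph functions over $\hat\gamma$ of two reconnected flows, with multipliers $\lambda_1,\lambda_2$ and weights $w_1,w_2$. They solve
\begin{equation}\label{e1}
w_i\,\partial_t\rho^{(i)}=-\cW'(\rho^{(i)})+\lambda_i\,\cA'(\rho^{(i)})\,.
\end{equation}
Now $\cA$ is the sum of a quadratic functional and of $\int|y_1-y_2|\,dx$ over the box.

We first estimate the multipliers. Let $\kappa$ be the curvature with respect to a continuous normal; it is bounded in $L^2$. Integrating \eqref{a5} between consecutive passages through the crossing and interpolating, we get
$$
|\lambda|\lesssim\|\kappa_s\|_\infty+\|\kappa\|_3^3\lesssim1+\|\kappa\|_{H^2}^{3/4}\,.
$$
Equation \eqref{a5} also gives $\|\kappa\|_{H^2}\lesssim1+\|V\|_2+|\lambda|$. Hence $|\lambda|\lesssim1+\|V\|_2^{3/4}$, and $\lambda_i\in L^{8/3}(T,T+\delta)$.

Put $r:=\rho^{(1)}-\rho^{(2)}$. Both flows have the same area. By property (ii), the set on which their differences $y_1-y_2$ have opposite signs has length $O((t-T)^{-1/4}\|r\|_\infty)$. Therefore
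$$
|\cA'(\rho^{(i)})r|\lesssim(t-T)^{-1/4}\|r\|_\infty^2\lesssim(t-T)^{-1/4}\|r\|_2^{3/2}\|r\|_{H^2}^{1/2}\,.
$$
The integrand of $\cW$ is a uniformly convex quadratic polynomial in $\rho''$, with coefficients depending smoothly on $(\theta,\rho,\rho')$. Since the $\rho^{(i)}$ are bounded in $H^2$,
$$
\big(\cW'(\rho^{(1)})-\cW'(\rho^{(2)})\big)r\ge2c\|r\|_{H^2}^2-C\|r\|_{C^1}^2\ge c\|r\|_{H^2}^2-C\|r\|_2^2\,.
$$
Finally, $w$ is a smooth function of $(\theta,\rho,\rho')$. Integrating by parts the term which contains $\partial_\theta\partial_t\rho^{(1)}$, we find
$$
\Big|\int\partial_tw_1\,r^2\Big|+\Big|\int(w_1-w_2)\,\partial_t\rho^{(2)}\,r\Big|\lesssim\big(\|\partial_t\rho^{(1)}\|_2+\|\partial_t\rho^{(2)}\|_2\big)\|r\|_2\|r\|_{H^2}\,.
$$

We test the difference of the two equations \eqref{e1} with $r$, the chain rule being justified by regularization in time. Young's inequality gives
$$
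\frac d{dt}\int w_1r^2\,d\theta\lesssim\sum_{i=1}^2\Big(1+\|\partial_t\rho^{(i)}\|_2^2+|\lambda_i|^{4/3}(t-T)^{-1/3}\Big)\int w_1r^2\,d\theta\,.
$$
The coefficient is integrable in time, because $\lambda_i\in L^{8/3}$. Since $r(T)=0$, Gronwall's lemma yields $r=0$. This completes the proof of Theorem~\ref{th:a1}.

\end{document}
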